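\documentclass[11pt,a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Const}{\operatorname{Const}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ow}{\mathcal{O}_{\mathrm w}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
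\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{Gravitating particles in a container: recurrence up to three bodies and unbounded heating from four bodies on}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For three or more Newtonian point masses in a bounded container, the energy surfaces have infinite volume, so Poincar\'e's recurrence theorem does not apply. Stellar dynamics predicts that such a system forms an ever tighter binary and heats up without bound. We determine the particle numbers for which unbounded heating occurs. The container is strictly convex and analytic. Its wall conserves energy and reflects diffusely with an arbitrarily small positive probability, and specularly otherwise. For all masses and every value of the energy we prove:
\begin{itemize}
\item With two or three bodies, almost every motion exists for all time and is recurrent.
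\item With four or more bodies, recurrence fails. The kinetic energy tends to infinity almost surely, for almost every initial condition from which one sufficiently fast impact on the wall has positive probability.
\end{itemize}
The forces are exactly Newtonian, and no kinetic or mean-field approximation is made.
\end{abstract}

\section{Introduction}

Poincar\'e's recurrence theorem appeared in 1890 in his memoir on the three-body problem, and it soon became the standard objection to irreversibility in a closed vessel. For gravitating point masses, however, closing the vessel does not make the theorem applicable, because a close pair can supply any amount of kinetic energy. This paper asks whether recurrence survives. We begin with the notation needed to state the question.

The \textbf{container} $\Omega\subset\R^3$ is a bounded convex domain with real-analytic boundary whose principal curvatures are at least $\kappa>0$, for example a ball. We write $n=n(y)$ for the inner unit normal at $y\in\partial\Omega$. It holds $N\ge2$ bodies with masses $m_i>0$, total mass $m$, positions $q_i$ and velocities $u_i$. Away from the wall,
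\begin{equation}\label{eq:newton}
\dot q_i=u_i,\qquad \dot u_i=\sum_{j\ne i}m_j\,\ba(q_j-q_i),\qquad \ba(x):=\frac{x}{|x|^3}.
\end{equation}
The \textbf{kinetic energy} and the \textbf{force function} are
\[
K:=\sum_iK_i,\quad K_i:=\frac{m_i|u_i|^2}{2},\qquad U:=\sum_{i<j}U_{ij},\quad U_{ij}:=\frac{m_im_j}{|q_i-q_j|}.
\]
We fix an arbitrary $E\in\R$. The \textbf{energy surface} $M$ consists of the states with distinct positions in $\Omega$ and $K-U=E$. It carries the Liouville measure $\lambda:=\delta(K-U-E)\dd q\dd u$.

\begin{definition}[Maxwell reflection]\label{def:motion}
Fix $\beta\in(0,1]$. A body that reaches the wall keeps its speed. With probability $1-\beta$ it is reflected specularly. With probability $\beta$ its new direction $\omega$ is drawn from the cosine law $\pi^{-1}(\omega\cdot n)_+\dd\omega$. All these choices are independent. An impact is \textbf{regular} if it is transversal and only one body is on the wall. The motion is continued up to its \textbf{lifetime} $t^+\le\infty$, the first time at which there is a singularity of \eqref{eq:newton}, an irregular impact or an accumulation of impacts.
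\end{definition}

Thus the wall exchanges no energy with the bodies.

For a self-gravitating gas in a sphere, the runaway known as the gravothermal catastrophe was inferred from entropy considerations by Antonov \cite{An} and by Lynden-Bell and Wood \cite{LW}. For finitely many point masses one has $\lambda(M)=\infty$ as soon as $N\ge3$, see \cite{Pa}. The expected mechanism is then Heggie's law \cite{He} that hard binaries become harder on average. Hut \cite[Section~7]{Hut} describes the resulting prediction: point masses in a box with reflecting walls form a pair that tightens indefinitely, and the temperature rises without bound. The closest quantitative work known to us is by Chabanol, Corson and Pomeau \cite{CCP}. They assume a random diffusion in phase space, deduce a scaling law in time and test it numerically on three trapped bodies.

Rigorous results on random walls cover a single particle \cite{CPSV} and interacting systems that possess a stationary probability measure \cite{GKI}. We know of no proof or disproof of the heating prediction for an energy-conserving wall. Infinite volume does not settle it, and in fact the prediction turns out to be false for $N=3$.

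\begin{definition}[Hot impacts]\label{def:hot}
An impact of body $i$ is \textbf{hot} if there are $d>0$ and two further bodies $j\neq k$ such that all bodies other than $i$ have distance greater than $d$ from the wall and
\[
\min\{K_i,\;E+U_{jk}\}>\frac{m_i\,m}{2\kappa d^2}.
\]
\end{definition}

Our main result is the following dichotomy.

\begin{theorem}[Recurrence and unbounded heating]\label{thm:main}
Let the masses, the energy $E$ and $\beta\in(0,1]$ be arbitrary.
\begin{enumerate}[(i)]
\item Let $N\le3$. For $\lambda$-almost every initial condition, almost surely $t^+=\infty$ and the motion returns to every neighbourhood of its initial state at arbitrarily late times.
\item Let $N\ge4$. For $\lambda$-almost every initial condition from which a hot impact has positive probability, almost surely the motion has infinitely many regular impacts and
\[
\lim_{t\uparrow t^+}K(t)=\infty,\qquad \lim_{t\uparrow t^+}\ \min_{i\ne j}|q_i(t)-q_j(t)|=0 .
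\]
\end{enumerate}
\end{theorem}

\begin{remark}[Scope of the theorem]\quad
\begin{enumerate}[(i)]
\item On every energy surface, the initial conditions whose first impact is regular and hot form a nonempty open set, since $U_{jk}$ can be made large. Hence recurrence holds if and only if $N\le3$.
\item No binary has to be present initially. Take any absolutely continuous distribution of positions and velocities, and multiply the velocities by a factor tending to infinity. The motion up to the first impact becomes free, and this impact is hot with probability tending to one.
\item We do not treat the purely specular wall $\beta=0$. For $N\ge4$ we do not decide whether $t^+=\infty$, nor whether the condition on hot impacts holds automatically almost everywhere.\hfill$\diamond$
\end{enumerate}
\end{remark}

The threshold can be guessed by counting. Suppose that a binary of size $v^{-2}$ has given all bodies speeds of order $v$. The flux of such states through the wall is of order $v^{3N-7}$. One crossing of the container changes the energy of a single body by a relative amount $v^{-2}$. The scale $v$ should therefore act like an electrical resistance of size $v^4/v^{3N-7}=v^{11-3N}$. Along a geometric sequence of scales these resistances are summable exactly for $N\ge4$.

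The proof of (ii) makes this count rigorous without following any actual motion for a long time. It uses the principle that a flow of finite energy forces transience \cite{Ly}, together with the comparison of a non-reversible chain with its symmetrization, see \cite{GL}. The randomness acts on only two variables at a time, and we spread it to the others by Lie brackets in the manner of H\"ormander \cite{Ho}. The proof of (i) estimates the flux through a sequence of surfaces, an idea used for singular orbits in \cite{FK2}. Here the flux is only bounded, and an additional averaging argument is needed.

The paper is organized as follows. Section~\ref{sec:prelim} introduces the Markov chain of impacts, coordinates for a tight binary and a notion of weak smallness. Sections~\ref{sec:grazing} and~\ref{sec:binary} contain two bracket computations, one for grazing impacts and one for a binary striking the wall. Section~\ref{sec:transience} combines them to prove (ii), and Section~\ref{sec:recurrence} proves (i).

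\paragraph{Some Notation}
The symbol $\Const$ denotes a positive constant whose value may change. Such constants, and those implied by $\cO(\cdot)$, may depend on $\Omega$, the masses, $E$ and fixed auxiliary sets and functions. They never depend on the scale $v$ or on the function $g$ of Section~\ref{sec:transience}. A \textbf{Lie module} is a set of smooth vector fields closed under sums, brackets and multiplication by smooth functions. If parameters are present, fields and functions depend smoothly on them.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Chain of Impacts}

Let $B_i$ be the set of triples $(y,q',u')$, where $y\in\partial\Omega$ is the position of body $i$ and $(q',u')$ are the positions in $\Omega$ and the velocities of the other bodies, such that the energy equation gives body $i$ a speed $s>0$. Writing $u_i=s\omega$, the states with body $i$ on the wall form $\Gamma_i:=B_i\times S^2$. Let $B$ and $\Gamma$ be the disjoint unions over $i$, let $\pi:\Gamma\to B$ be the projection, and put $\Gamma^\pm:=\{\pm\,\omega\cdot n>0\}$. The flux of $\lambda$ through $\Gamma_i$ is
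\begin{equation}\label{eq:flux}
\mu=m_i^{-1}s^2\,|\omega\cdot n|\dd\omega\dd y\dd q'\dd u'.
\end{equation}

A \textbf{segment} is an orbit of \eqref{eq:newton} between consecutive regular impacts. Almost every point of $M$ lies on a segment, because each alternative has measure zero:
\begin{itemize}
\item An orbit that stays bounded up to a singularity ends in a collision, by von Zeipel's theorem \cite{Mc}. Collision orbits have Liouville measure zero on every energy surface \cite{FK1}.
\item An orbit that stays in $\Omega$ forever has total momentum zero.
\item Irregular impacts lie in submanifolds of codimension at least two.
\end{itemize}
Hence the map $T:\Gamma^+\to\Gamma^-$ from the beginning to the end of a segment is a $\mu$-preserving bijection modulo null sets, and $\lambda=\dd\mu\dd t$ along segments.

Applying $T$ and then the reflection defines a Markov chain $(X_k)$ on $\Gamma^+$. We call its transition operator $P$. By \eqref{eq:flux} it preserves $\mu$, so for almost every starting point it is almost surely defined for all $k$.

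Induction on the number of impacts gives the following \textbf{domination property}. If motions start with the measure $\lambda$, then those still existing at time $t$ are distributed by a measure $\le\lambda$, and their impacts have intensity $\le\dd\mu\dd t$. Likewise, if motions enter a region with the flux measure and are stopped on leaving it, then the total measures of their occupation, their impacts and their exits are bounded by $\lambda$ and by the respective flux measures.

For bounded functions $f$ on $\Gamma^+$ and $g$ on $B$ we put
\[
\cE_\beta(f):=\int_{\Gamma^+}\Ex_x\big(f(X_1)-f(x)\big)^2\dd\mu(x),\qquad
\cD(g):=\int_{\Gamma^+}(g\circ\pi\circ T-g\circ\pi)^2\dd\mu .
\]
Let $\bar f$ be the function on $B$ obtained by averaging $f$ with the cosine law. Splitting off the conditional variance gives
\begin{equation}\label{eq:E1}
\cE_1(f)=\int_{\Gamma^+}\big[(f-\bar f\circ\pi\circ T)^2+(f-\bar f\circ\pi)^2\big]\dd\mu,
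\end{equation}
and therefore
\begin{equation}\label{eq:DE}
\cD(\bar f)\le2\,\cE_1(f)\le2\beta^{-1}\cE_\beta(f).
\end{equation}

\begin{lemma}[Energy of visiting probabilities]\label{lem:energy}
Let $A\subset\Gamma^+$ satisfy $\mu(A)<\infty$, and let $a,\eta\in(0,1]$. At every step $k\ge0$, mark the chain with probability $a\one_A(X_k)$ and then kill it with probability $\eta$. Let $f_{a,\eta}(x)$ be the probability that the chain started at $x$ is ever marked. Then
\[
f_{a,\eta}\in L^1(\mu),\qquad \cE_\beta(f_{a,\eta})\le2a\,\mu(A).
\]
The probability $\lim_{\eta\downarrow0}f_{1,\eta}$ of visiting $A$ has finite energy $\cE_\beta$. The probability $\lim_{a\downarrow0}\lim_{\eta\downarrow0}f_{a,\eta}$ of visiting $A$ infinitely often has energy zero.
\end{lemma}

\begin{proof}
The function $f=f_{a,\eta}$ is at most $a\sum_k(1-\eta)^kP^k\one_A$, so it is integrable. It satisfies $f=a\one_A+(1-a\one_A)(1-\eta)Pf$, so $f-Pf\le a\one_A$. By invariance of $\mu$,
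\[
\cE_\beta(f)=2\int f\,(f-Pf)\dd\mu\le2a\,\mu(A).
\]
The statements on the limits follow from Fatou's lemma.
\end{proof}

\subsection{Coordinates for a Tight Binary}

For large $v$ put $\varepsilon:=v^{-2}$. In \textbf{normalized variables}, velocities are divided by $v$ and time is multiplied by $v$. The gravitational constant becomes $\varepsilon$, and the energy equation becomes $K-\varepsilon U=\varepsilon E$.

We describe bodies $1,2$ by their total mass $m_0$, their centre of mass $q_0$ with velocity $u_0$, and
\[
x:=\frac{q_1-q_2}{\varepsilon},\qquad w:=u_1-u_2,\qquad b:=\frac{m_1m_2}{|x|}-\frac{m_1m_2}{2m_0}|w|^2 .
\]
Thus $b$ is the binding energy. The non-collision Kepler orbits with $b=1$ form a four-dimensional manifold $\cS$. By the scaling $(x,w)\mapsto(bx,w/\sqrt b)$, a bound state with $x\times w\ne0$ is described by $b$, a \textbf{shape} $\sigma\in\cS$ and a uniformly rotating \textbf{phase} $\theta\in\R/\mathbb Z$, whose origin is chosen locally on $\cS$. Shape and phase do not depend on $v$. Scaling also gives
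\[
\dd x\dd w=\Const\, b^{-5/2}\dd b\dd\sigma\dd\theta
\]
for a smooth measure $\dd\sigma$, and the Kepler frequency is $\varpi(b)=\Const\,b^{3/2}$.

The \textbf{reduced system} consists of the point masses $0,3,\dots,N$ with gravitational constant $\varepsilon$ and energy $b+\varepsilon E$.

\begin{lemma}[A tight binary is almost a point mass]\label{lem:point}
Suppose that $(b,\sigma)$ starts in a compact set and that, during a bounded interval of normalized time, the bodies $0,3,\dots,N$ stay a fixed distance apart and the bodies $1,2$ do not touch the wall. Then
\[
\dot b,\ \dot\sigma=\cO(\varepsilon^2),\qquad \dot\theta=\varpi(b)/\varepsilon+\cO(\varepsilon^2).
\]
The accelerations and the energy equation of the bodies $0,3,\dots,N$ are those of the reduced system up to $\cO(\varepsilon^3)$.
\end{lemma}

\begin{proof}
We have $\dot x=w/\varepsilon$ and $\dot w=-m_0\ba(x)/\varepsilon+\cO(\varepsilon^2)$, where the error is the tidal force. This gives the first claim. For the second, expand the interaction with bodies $1,2$ around $q_0$. The terms linear in $\varepsilon x$ cancel.
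\end{proof}

Let $z$ collect the positions and velocities of the bodies $0,4,\dots,N$. Then $(y,z,b,\sigma,\theta)$ are coordinates on a part of $B_3$. Passing to normalized variables in \eqref{eq:flux} produces the factor $v^{2+3(N-1)}\varepsilon^3=v^{3N-7}$. So $\hat\mu:=v^{7-3N}\mu$ is given on $\Gamma_3$ by
\begin{equation}\label{eq:muhat}
\hat\mu=\Const\,s^2|\omega\cdot n|\,b^{-5/2}\dd\omega\dd y\dd z\dd b\dd\sigma\dd\theta .
\end{equation}
We normalize the flux through all other sections by the same factor.

\subsection{Weakly Small Derivatives}

Let $W$ be a relatively compact open subset of a manifold. Vector fields, densities and coordinate changes are assumed to be smooth near $\overline W$, jointly with $\varepsilon\in[0,\varepsilon_0]$.

\begin{definition}[Weak smallness]
A family of distributions $R$ on $W$ is $\Ow(\delta)$ if, for some fixed $k$,
\[
|R(\psi)|\le\Const\,\delta\,\|\psi\|_{C^k}\qquad\text{for all }\psi\in C_c^\infty(W).
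\]
\end{definition}

\begin{lemma}[Weak bracket principle]\label{lem:weak}
Let $F:W\to[0,1]$ be a family of measurable functions.
\begin{enumerate}[(i)]
\item The vector fields $Z$ with $ZF=\Ow(\delta)$ form a Lie module.
\item If $W$ is a box and this module contains all coordinate fields, then $\int F(\varphi-\varphi')=\cO(\delta)$ for any two fixed probability densities $\varphi,\varphi'\in C_c^\infty(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Differential operators preserve the class $\Ow(\delta)$, and $[Z,Z']F=Z(Z'F)-Z'(ZF)$. This proves (i). In (ii), $\varphi-\varphi'$ is the divergence of a compactly supported smooth field.
\end{proof}

For a smooth, compactly supported probability density $\rho$ on $\cS$ we write
\[
\langle F\rangle:=\int F\rho(\sigma)\dd\sigma\dd\theta .
\]
The next lemma lets us pass through a flight without any control of the phase.

\begin{lemma}[Averaging over the binary]\label{lem:average}
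Let $J:(\xi,\sigma,\theta)\mapsto(\xi',\sigma',\theta')$ be the map given by the flow between two sections, with normalized flux densities $j(\xi)+\cO(\delta)$ and $j'(\xi')+\cO(\delta)$, where $j,j'$ are smooth and positive. Let $S$ be a diffeomorphism carrying $j\dd\xi$ to $j'\dd\xi'$. Suppose that $\xi'=S(\xi)+\cO(\delta)$ and $\sigma'=\sigma+\cO(\delta)$, and that the corresponding estimates hold for $J^{-1}$. Then, for $0\le F\le1$,
\[
\langle F\circ J\rangle-\langle F\rangle\circ S=\Ow(\delta).
\]
\end{lemma}

\begin{proof}
Given a test function $\psi(\xi)$, put $\tilde\psi:=\psi\rho/j$. Up to $\cO(\delta\|\psi\|_{C^0})$, the integral $\int\langle F\circ J\rangle\psi$ is the flux integral of $(F\circ J)\,\tilde\psi$. This equals the flux integral of $F\cdot(\tilde\psi\circ J^{-1})$. Since $\tilde\psi$ does not depend on $\theta$, we have $\tilde\psi\circ J^{-1}=\tilde\psi(S^{-1}\xi',\sigma')+\cO(\delta\|\psi\|_{C^1})$. Substituting $\xi'=S(\xi)$ gives the claim.
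\end{proof}

\section{Considerations of grazing impacts}\label{sec:grazing}

This section applies to both the original and the reduced system. Consider point masses with gravitational constant $\varepsilon\ge0$, and regard $\varepsilon$ and the energy as parameters. Body $i$ is on the wall at $y$, and $z$ denotes the positions and velocities of the other bodies. Near tangential directions we use the coordinates $(y,z,\vartheta,p)$ on $\Gamma_i$, where $p:=\omega\cdot n$ and $\vartheta$ is the angle of the tangential part of $\omega$. Let $\cG:=\{p=0\}$.

With $\mathrm{II}$ the second fundamental form of the wall, fix a point of $\cG$ at which
\begin{equation}\label{eq:glide}
c:=s^2\,\mathrm{II}(\omega,\omega)-n\cdot\dot u_i>0 .
\end{equation}
Ignore the wall for a moment. Along nearby orbits, the signed distance of body $i$ from the wall has the form $t\,(sp-ct/2+\cO(|pt|+t^2))$. The second factor has a unique small zero $t=2sp/c+\cO(p^2)$, which depends smoothly on all variables. Flowing for this time defines a smooth involution of $\Gamma_i$ near our point. It fixes $\cG$ and equals $T$ for small $p>0$, so we call it $T$ as well.

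The fields $\partial_\vartheta,\partial_p$ are tangent to the fibres of $\pi$, and $T_*\partial_p$ is tangent to the fibres of $\pi\circ T$. Let $\cL$ be the Lie module they generate. The first step below recovers the gliding field familiar from boundary value problems \cite{MS}.

\begin{proposition}[Brackets at a grazing impact]\label{prop:grazing}\quad
\begin{enumerate}[(i)]
\item If $\varepsilon>0$ at the chosen point, then near this point $\cL$ contains every vector field.
\item If $\varepsilon=0$ at the chosen point and the other bodies are not all at rest, then near this point, and for small $\varepsilon\ge0$, $\cL$ contains $\varepsilon Z$ for every vector field $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Along $\cG$, the Newtonian vector field $X$ is tangent to $\Gamma_i$, and $T_*\partial_p=\partial_p+(2s/c)X$. After removing the components along $\partial_\vartheta$ and $\partial_p$, we find an element of $\cL$ whose restriction to $\cG$ is
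\[
s\,\omega\cdot\partial_y+V,\qquad V:=\sum_{j\ne i}\big(u_j\cdot\partial_{q_j}+\dot u_j\cdot\partial_{u_j}\big).
\]
This field and $\partial_\vartheta$ are tangent to $\cG$, so their brackets can be computed on $\cG$. Neither $s$ nor $V$ depends on $\vartheta$. One and two brackets with $\partial_\vartheta$ therefore give both coordinate fields $\partial_y$, and hence also $V$. Repeated brackets of $\partial_y$ with $V$ give
\begin{equation}\label{eq:kicks}
\varepsilon\,m_i\sum_{j\ne i}\partial_y^\alpha\,\ba(y-q_j)\cdot\partial_{u_j},\qquad|\alpha|\ge1 .
\end{equation}

We claim that the sums in \eqref{eq:kicks} span all velocity directions. Otherwise there are vectors $c_j$, not all zero, such that all derivatives of $\phi(y):=\sum_jc_j\cdot\ba(y-q_j)$ along the wall vanish at one point. By analyticity, $\phi$ is constant on $\partial\Omega$. It is harmonic outside $\Omega$ and decays like a dipole potential, so the flux of $\nabla\phi$ through $\partial\Omega$ is zero. Green's identity gives $\int_{\R^3\setminus\Omega}|\nabla\phi|^2=0$. By analytic continuation $\phi$ vanishes on $\R^3\setminus\{q_j\}$, so all $c_j=0$. This proves the claim.

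Thus we obtain $\varepsilon\partial_{u_j}$, and then $[\varepsilon\partial_{u_j},V]=\varepsilon\partial_{q_j}$. Altogether, $\cL$ contains fields $Z_1,\dots,Z_5$ and $Z_l'$ that restrict on $\cG$ to
\[
\partial_p,\ \partial_\vartheta,\ \partial_{y_1},\ \partial_{y_2},\ V\qquad\text{and}\qquad\varepsilon\,\partial_{z_l},
\]
respectively. This proves (i).

For (ii), note that at $\varepsilon=0$ the map $T$ moves $z$ only along its free orbit. So at $\varepsilon=0$ all of $\cL$ lies in the involutive distribution spanned by $\partial_p,\partial_\vartheta,\partial_{y_1},\partial_{y_2},V$. Since $V\ne0$, the fields $Z_1,\dots,Z_5$ form a local frame of it. Hence $Z_l'=\sum_kc_{lk}Z_k$ at $\varepsilon=0$, with smooth functions $c_{lk}$ that vanish on $\cG$. The field
\[
Z_l'':=\varepsilon^{-1}\Big(Z_l'-\sum_kc_{lk}Z_k\Big)
\]
is therefore smooth up to $\varepsilon=0$ and equals $\partial_{z_l}$ on $\cG$. Together with $Z_1,\dots,Z_4$, these fields form a frame near our point, and $\varepsilon Z_l''\in\cL$.
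\end{proof}

\section{Considerations of a binary at the wall}\label{sec:binary}

On the length scale of a tight binary the wall is flat and the other bodies are invisible. We therefore study two bodies with gravitational constant $1$ in the half-space $\{q\cdot n>0\}$, modulo translations along the wall. The energy is a parameter.

Consider segments on which body $1$ leaves the wall at $y_1$ at time $0$ with velocity $u_1$, and body $2$ reaches the wall at $y_2\ne y_1$ at a small time $t$ with velocity $u_2$. Here $u_1\cdot n>0>u_2\cdot n$. Let $\omega_1,\omega_2$ be the directions of these two velocities. Then
\[
\omega_1,\quad\omega_2,\quad e:=\tfrac12m_1|u_1|^2,\quad x:=y_1-y_2,\quad t
\]
are analytic coordinates on this family of segments. By transversality, everything extends analytically across $t=0$. Let $\cL_0$ be the Lie module generated by the fields tangent to the fibres of $\pi$ or of $\pi\circ T$.

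\begin{proposition}[Brackets at an almost simultaneous impact]\label{prop:binary}
Near every point with $t=0$, the module $\cL_0$ contains $t^3Z$ for every vector field $Z$.
\end{proposition}

\begin{proof}
Let $D$ be the derivative of $\ba$ at $x$. It is symmetric and invertible, preserves $n^\perp$, and satisfies $Dn=n/|x|^3$.

Along a fibre of $\pi$ we vary $u_1$ by a vector $\eta_1\perp u_1$ and keep the other data at time $0$ fixed. The linearized equations give
\[
\delta q_2(t)=\tfrac16m_1t^3D\eta_1+\cO(t^4),\qquad \delta u_2(t)=\cO(t^2).
\]
Consequently $\delta e=0$, $\delta\omega_2=\cO(t^2)$ and
\[
\delta t=-\frac{n\cdot\delta q_2(t)}{n\cdot u_2},\qquad \delta x=-\delta q_2(t)-u_2\,\delta t .
\]
Along a fibre of $\pi\circ T$ we vary $u_2$ by $\eta_2\perp u_2$ and integrate backwards. This gives
\[
\delta q_1(0)=-\tfrac16m_2t^3D\eta_2+\cO(t^4),\qquad \delta u_1(0)=\tfrac12m_2t^2D\eta_2+\cO(t^3).
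\]
Consequently $\delta\omega_1=\cO(t^2)$ and
\[
\delta e=\tfrac12m_1m_2t^2\,u_1\cdot D\eta_2+\cO(t^3),\qquad
\delta t=\frac{n\cdot\delta q_1(0)}{n\cdot u_1},\qquad \delta x=\delta q_1(0)-u_1\,\delta t .
\]

Let $\cM$ be the module spanned by
\[
(R_1,R_2,R_3,R_4):=(t^2\partial_e,\ t^3\partial_{x_1},\ t^3\partial_{x_2},\ t^3\partial_t),
\]
and let $\partial_a$, $a=1,\dots,4$, be coordinate fields for $(\omega_1,\omega_2)$. After inverting a matrix of the form $I+\cO(t^2)$, we obtain generators
\[
W_a=\partial_a+\sum_l\alpha_a^l\,R_l
\]
of $\cL_0$ with analytic coefficients. Since $[\cM,\cM]\subset t\cM$, we have, modulo $t\cM$,
\[
[W_a,W_{a'}]\equiv\sum_l(\partial_a\alpha^l_{a'}-\partial_{a'}\alpha^l_a)R_l,\qquad
\Big[W_a,\sum_lf_lR_l\Big]\equiv\sum_l(\partial_af_l)R_l .
\]
It suffices to show that the coefficient vectors of the iterated brackets span $\R^4$ at our point, because then $\cM\subset\cL_0$ nearby.

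Suppose that $(c_e,c_x,c_t)$, with $c_x\in n^\perp$, annihilates all these vectors. Fix $e,x$ and $t=0$. By analyticity, the corresponding combination $\alpha$ of the one-forms $\alpha^l$ is closed on an open set of pairs $(\omega_1,\omega_2)$. With $\phi(u):=(c_x\cdot u-c_t)/(n\cdot u)$, the formulas above read
\begin{align*}
6\alpha={}&m_1\big(\phi(u_2)\,n-c_x\big)\cdot D\,\mathrm du_1+m_2\big(\phi(u_1)\,n-c_x\big)\cdot D\,\mathrm du_2\\
&+3m_1m_2c_e\,u_1\cdot D\,\mathrm du_2 .
\end{align*}
So for all $\eta_1\perp u_1$ and $\eta_2\perp u_2$,
\[
3m_1m_2c_e|x|^3\,\eta_1\cdot D\eta_2+m_2\,\mathrm d\phi_{u_1}(\eta_1)\,(n\cdot\eta_2)-m_1\,\mathrm d\phi_{u_2}(\eta_2)\,(n\cdot\eta_1)=0 .
\]
First take $\eta_1=n\times u_1$ and $\eta_2=n\times u_2$. These vectors fill open subsets of $n^\perp$, so $c_e=0$. Next take $\eta_1=n\times u_1$ and $n\cdot\eta_2\ne0$. Then $c_x\cdot(n\times u_1)=0$ for an open set of directions, so $c_x=0$. What remains is
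\[
c_t\,(n\cdot\eta_1)(n\cdot\eta_2)\Big(\frac{m_2}{(n\cdot u_1)^2}-\frac{m_1}{(n\cdot u_2)^2}\Big)=0,
\]
which forces $c_t=0$.
\end{proof}

\section{Unbounded heating of at least four bodies}\label{sec:transience}

Throughout this section $N\ge4$. Let $\cH\subset B_3$ be the open set of points satisfying Definition~\ref{def:hot} with $i=3$ and $\{j,k\}=\{1,2\}$.

\subsection{Comparison of Neighbouring Scales}

\begin{proposition}[Resistance between two scales]\label{prop:scales}
There are $\ell>1$, $\gamma>0$ and, for large $v$, probability measures $\nu_v$ on $\cH$ with the following properties. The density of $\nu_v$ with respect to $\pi_*\mu$ is at most $\Const\,v^{7-3N}$, and every measurable $g:B\to[0,1]$ satisfies
\[
|\nu_v(g)-\nu_{\ell v}(g)|\le\Const\,v^{-\gamma}\big(1+\cD(g)^{1/2}\big).
\]
\end{proposition}

\begin{proof}
We work in normalized variables and put $\Delta:=1+\cD(g)^{1/2}$. Since $3N-7\ge5$, the Cauchy--Schwarz inequality gives
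\begin{equation}\label{eq:CS}
\int|g\circ\pi\circ T-g\circ\pi|\dd\hat\mu\le\Const\,\varepsilon^{5/4}\Delta
\end{equation}
on sets of bounded $\hat\mu$-measure. This is the only place where $N\ge4$ is needed.

We choose a reference state of the reduced system with $\varepsilon=0$. Take distinct points $y^*,y_0^*\in\partial\Omega$. Body $3$ is at $y^*$ with speed $1$. The bodies $4,\dots,N$ rest at distinct interior points. Body $0$ is at $y_0^*+t^*n(y_0^*)$ with velocity $-n(y_0^*)$. We take $t^*>0$ so small that, if body $3$ leaves in the direction $n(y^*)$, the bodies stay apart up to time $t^*$ and the next impact is that of body $0$. With $b$ equal to the total kinetic energy, this defines a point of $(y,z,b)$-space. Let $\cN$ be a small box around it.

Let $\rho$ be concentrated near a circular orbit in the plane $n(y_0^*)^\perp$. All neighbourhoods below are small but independent of $\varepsilon$ and $g$. We shall show that all derivatives of
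\[
G(y,z,b):=\langle g\rangle
\]
are weakly small on $\cN$. We also regard $G$ as a function of $(y,z,b,\omega)$.

\medskip\noindent\emph{Step 1: the variables $y$ and $z$.}
Condition \eqref{eq:glide} holds at the reference state for tangential $\omega$. Restrict $\vartheta$ to a short interval and $p$ to an interval $(p_1,2p_1)$ with a small fixed $p_1>0$. Let $T_{\rm red}$ be the segment map of the reduced system, which leaves $b$ unchanged and preserves the reduced flux. By Lemma~\ref{lem:point} and \eqref{eq:muhat}, Lemma~\ref{lem:average} applies with $J=T$, $S=T_{\rm red}$ and $\delta=\varepsilon^2$. Together with \eqref{eq:CS} it gives
\[
G\circ T_{\rm red}-G=\Ow(\varepsilon^{5/4}\Delta).
\]
The fields $\partial_\vartheta,\partial_p$ annihilate $G$, and $(T_{\rm red})_*\partial_p$ annihilates $G\circ T_{\rm red}$. By Lemma~\ref{lem:weak}(i), $ZG=\Ow(\varepsilon^{5/4}\Delta)$ for all $Z\in\cL$. Proposition~\ref{prop:grazing}(ii) now yields
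\begin{equation}\label{eq:step1}
\partial_yG,\ \partial_zG=\Ow(\varepsilon^{1/4}\Delta).
\end{equation}

\medskip\noindent\emph{Step 2: the binary on the wall.}
Let $z'$ collect the positions and velocities of the bodies $3,\dots,N$, near their reference values at time $t^*$. On $B_1$, near $y=y_0^*$, we use the coordinates $y$, $z'$, $u_2$, the tangential part of $x$, and
\[
\zeta:=\varepsilon^{-1}\dist(q_2,\partial\Omega),
\]
extended by the signed distance. Call a vector field \emph{internal} if it has no components along $y$ and $z'$. Fix a compact set on which $\zeta=0$, $x\ne0$, $s>0$ and $u_2\cdot n<0$, and take $\omega$ near $n$.

If time is measured in units of $\varepsilon$, the equations of motion are smooth up to $\varepsilon=0$. So are the density of $\hat\mu$ and the map $\Gamma_1^+\to\Gamma_2^-$ given by the transversal passage of body $2$ through the wall. For small $\zeta>0$ this map is $T$. At $\varepsilon=0$ it fixes $y$ and $z'$ and is the map of Section~\ref{sec:binary}, with $t/\zeta$ smooth and positive.

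By \eqref{eq:CS}, the fields tangent to the fibres of $\pi\circ T$ send $g\circ\pi$ to $\Ow(\varepsilon^{5/4}\Delta)$. Replacing them by their values at $\varepsilon=0$ adds an error $\Ow(\varepsilon)$, because $g$ is bounded. The fields tangent to the fibres of $\pi$ annihilate $g\circ\pi$. Lemma~\ref{lem:weak}(i) and Proposition~\ref{prop:binary} therefore give
\begin{equation}\label{eq:step2}
\zeta^3\,Wg=\Ow(\varepsilon\Delta)\qquad\text{for every internal field }W,
\end{equation}
on the part $\{\zeta>0\}$ of a neighbourhood of the compact set. The same holds on $B_2$.

\medskip\noindent\emph{Step 3: the binding energy.}
Now let body $3$ leave the wall in a direction near $n(y^*)$. Choose a constant $L$ larger than all occurring values of $|x|$. The segment crosses the section
\[
\Sigma:=\{\dist(q_0,\partial\Omega)=L\varepsilon\}.
\]
On $\Sigma$ we use the coordinates $(y_0,u_0,z',\sigma,\theta)$, where $y_0$ is the wall point nearest to $q_0$ and $n=n(y_0)$. The normalized flux density is $\Const\,|u_0\cdot n|\,b^{-5/2}+\cO(\varepsilon)$, where $b$ may be replaced by the kinetic energy of the bodies $0,3,\dots,N$.

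For a point of $\Sigma$, let $F$ be the value of $g\circ\pi$ at the end of its segment. Let $S:(y,z,b,\omega)\mapsto(y_0,u_0,z')$ be the free flight until body $0$ reaches the wall. Lemmas~\ref{lem:point} and~\ref{lem:average} and \eqref{eq:CS} give
\begin{equation}\label{eq:link}
\langle F\rangle\circ S-G=\Ow(\varepsilon\Delta).
\end{equation}

Replace $\theta$ by $\theta_0:=\theta+L\,\varpi(b)/|u_0\cdot n|$, with $b$ as just described. This does not change the averages $\langle\cdot\rangle$. At $\varepsilon=0$, $\theta_0$ is the phase at which $q_0$ would cross the wall. Let $\iota$ be the value of $n\cdot x/|x|$ at shape $\sigma$ and phase $\theta_0$. In the new coordinates put
\[
Z:=n\cdot\partial_{u_0}.
\]
This field is divergence free, and $Z\iota=0$.

By the choice of $\rho$, bodies $1$ and $2$ both approach the wall with normal speed at least $1/2$. Hence the flow maps from $\Sigma$ to their passages through the wall are smooth up to $\varepsilon=0$. They carry $Z$ to an internal field plus $\varepsilon$ times a smooth field. At $\varepsilon=0$, when $q_0$ crosses the wall, the two bodies have the heights $(m_2/m_0)|x|\iota$ and $-(m_1/m_0)|x|\iota$. So if $|\iota|\ge\delta\gg\varepsilon$, the sign of $\iota$ decides which body strikes first, and at this impact the other body has height $\zeta\ge\delta/\Const$. If $\rho$ and the neighbourhoods are concentrated enough, all these impacts lie where \eqref{eq:step2} holds.

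Let $\psi(y_0,u_0,z')$ be a test function. Split $\psi\rho$ by a smooth partition of unity in $\iota$ into parts supported in $\{\iota>\delta\}$, $\{\iota<-\delta\}$ and $\{|\iota|<2\delta\}$. The cut-off functions commute with $Z$. The third set has measure $\cO(\delta)$, because $x/|x|$ is uniformly distributed under $\dd\sigma\dd\theta$. On the first two sets we divide the test function by $\zeta^3$ and apply \eqref{eq:step2}. For a fixed $k\ge1$ we obtain
\[
\Big|\int\langle F\rangle\,Z\psi\Big|\le\Const\,\big(\delta+\delta^{-k-3}\varepsilon\Delta\big)\|\psi\|_{C^k}.
\]
With $\delta:=\varepsilon^{1/(k+4)}$ this says $Z\langle F\rangle=\Ow(\delta\Delta)$. By \eqref{eq:link}, $(S^*Z)G=\Ow(\delta\Delta)$. The $b$-component of $S^*Z$ is $m_0\,u_0\cdot n\ne0$. Its other components are covered by \eqref{eq:step1} and by $\partial_\omega G=0$. Therefore
\begin{equation}\label{eq:step3}
\partial_bG=\Ow(\delta\Delta).
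\end{equation}

\medskip\noindent\emph{Step 4: the measures.}
Fix a probability density $\varphi\in C_c^\infty(\cN)$. In the variables normalized at scale $v$, define
\[
\nu_v:=\varphi(y,z,b)\,\rho(\sigma)\dd y\dd z\dd b\dd\sigma\dd\theta .
\]
The bound on the density follows from \eqref{eq:muhat}. On the support, the unnormalized energies $K_3$ and $U_{12}$ are at least $v^2/\Const$, and the bodies other than $3$ keep a fixed distance from the wall. So the support lies in $\cH$ for large $v$.

In the same variables, $\nu_{\ell v}$ has the same form, with $\varphi$ replaced by its image $\varphi_\ell$ under multiplication of the velocities by $\ell$ and of $b$ by $\ell^2$. Fix $\ell>1$ so close to $1$ that $\varphi_\ell\in C_c^\infty(\cN)$. Then $\nu_v(g)-\nu_{\ell v}(g)=\int G(\varphi-\varphi_\ell)$. The claim follows from \eqref{eq:step1}, \eqref{eq:step3} and Lemma~\ref{lem:weak}(ii), with $\gamma=2/(k+4)$.
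\end{proof}

\subsection{Invariant Functions and Escape to High Energies}

\begin{lemma}[Invariant functions are constant on hot impacts]\label{lem:const}
If $g$ is bounded and $\cD(g)=0$, then $g$ is almost everywhere constant on $\cH$.
\end{lemma}

\begin{proof}
On $\cH$ we have $\kappa s^2>m/d^2\ge|\dot u_3|$, so \eqref{eq:glide} holds for the original system. The function $g\circ\pi=g\circ\pi\circ T$ is annihilated by $\cL$ on $\{p>0\}$. By Proposition~\ref{prop:grazing}(i), $g$ is almost everywhere constant near each point of $\cH$.

It remains to see that $\cH$ is connected. Starting from a point of $\cH$, shrink the velocities of the bodies other than $3$ to zero. This increases $K_3$, and afterwards $K_3=E+U\ge E+U_{12}$. Next move $q_1$ towards $q_2$ inside the convex set $\{\dist(\cdot,\partial\Omega)>d\}$, perturbing the path to avoid the other bodies. Any two points of $\cH$ are joined in this way to the set where all bodies other than $3$ are at rest at distance greater than $d'$ from the wall and $|q_1-q_2|<r_0$. Here $d'$ is the smaller of the two values of $d$. This set is connected, and it lies in $\cH$ for small $r_0$.
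\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $\mu(A)<\infty$, and let $f=f_{a,\eta}$ be as in Lemma~\ref{lem:energy}. Since $f$ is integrable, $\nu_v(\bar f)\to0$ as $v\to\infty$. Summing Proposition~\ref{prop:scales} over the scales $\ell^jv$ and using \eqref{eq:DE}, we get
\[
\nu_v(\bar f)\le\Const\,v^{-\gamma}\Big(1+\sqrt{4a\,\mu(A)/\beta}\Big).
\]
Let $h$ be the probability of infinitely many visits to $A$. Letting $\eta\downarrow0$ and then $a\downarrow0$ gives $\nu_v(\bar h)\le\Const\,v^{-\gamma}$.

On the other hand $\cE_\beta(h)=0$. So $h=\bar h\circ\pi$ by \eqref{eq:E1}, and $\bar h$ is almost everywhere constant on $\cH$ by Lemma~\ref{lem:const}. Letting $v\to\infty$ shows that the constant is zero. By relabelling the bodies, $h$ vanishes at almost every hot impact. Moreover, $\cE_\beta(h)=0$ implies that $h(X_k)=h(X_0)$ for all $k$, almost surely, for almost every $X_0$. Hence $h=0$ at almost every point from which a hot impact has positive probability.

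We apply this to the set $A_R$ of all points of $\Gamma^+$ whose segment meets $\{K\le R\}$. The set $\{K\le2R\}$ has finite measure for both $\lambda$ and $\mu$, and $|\dot K|$ is bounded on it. A segment from $A_R$ therefore either starts in this set or spends a time bounded from below in it. So $\mu(A_R)<\infty$.

Thus, almost surely, for every $R\in\mathbb N$ only finitely many segments meet $\{K\le R\}$. This means that $K(t)\to\infty$ as $t\uparrow t^+$. Since $U=K-E$, the minimal distance tends to zero.
\end{proof}

\section{Recurrence of at most three bodies}\label{sec:recurrence}

We first let $N=3$. Write $r$ for the minimal distance between two bodies, and fix $\Lambda$ with $K\le\Lambda/r$ on $M$. Where $\{1,2\}$ is the closest pair, integration over $(u_1,u_2)\in\R^6$ turns $\lambda$ into
\begin{equation}\label{eq:marginal}
\Const\,(E+U-K_3)_+^2\dd q\dd u_3\le\Const\,r^{-2}\dd q\dd u_3 .
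\end{equation}

\subsection{Decoupling of the Binary and the Third Body}

The third body displaces the binary by $\cO(\varepsilon)$, which is comparable to the size of the binary. It therefore changes the outcome of the next encounter of the binary with the wall. We show that it does not change the law of this outcome in the limit.

\begin{lemma}[Asymptotic independence]\label{lem:decouple}
Let $M_v$ be the set of states in which $\{1,2\}$ is the closest pair and $v^2\le K_3\le2v^2$. Then $\lambda(M_v)/v$ has a finite positive limit.

Start the motion with $\beta=1$ from the normalized restriction of $\lambda$ to $M_v$. On each bounded interval of normalized time it exists with probability tending to one. The paths of $q_0$, $q_3$ and $|u_3|$, together with the values of $u_3$ at finitely many fixed times, converge in law. In the limit $|u_3|$ is constant and $q_0$ never meets $q_3$. Given $|u_3|$, the pair $(q_3,u_3)$ is a stationary free billiard with cosine reflection, independent of $q_0$.
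\end{lemma}

\begin{proof}
\emph{The initial law.} In normalized variables, $\lambda/v$ converges on $M_v$ to
\[
\Const\,b^{-5/2}\dd q_0\dd u_0\dd\sigma\dd\theta\dd q_3\dd u_3,\qquad b=K_3+\tfrac12m_0|u_0|^2,\quad1\le K_3\le2 .
\]
The total masses converge too, since \eqref{eq:marginal} provides the integrable majorant $|x|^{-2}$ on $\{|x|\le\Lambda\}$. So the convergence holds in total variation, and we may start from the limit law.

\emph{The limit process.} Fix $L>2m_1m_2$, so that $|x|<L$ whenever $b\ge1/2$. An \emph{encounter} begins when $\dist(q_0,\partial\Omega)$ falls to $L\varepsilon$ and ends when it returns to this value. Between encounters the bodies $1,2$ do not touch the wall.

After magnification by $1/\varepsilon$, the limit of an encounter is the two-body motion in a half-space with cosine reflection and energy $-K_3$. Modulo translations, the Liouville volume of the layer in which it takes place and the flux through the wall are finite. Indeed, they are bounded by multiples of $\int(m_1m_2/|x|-K_3)_+^{\,j}\dd x$ with $j=2$ and $j=5/2$. By the domination property, for almost every entrance state the encounter almost surely ends after finitely many regular impacts, and the entering flux is sent to a measure bounded by the outgoing flux.

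We define the limit motion of the binary by alternating such encounters, which take no time, with straight flights across $\Omega$. Each encounter starts with a new, uniformly distributed phase. The entrance states form a Markov chain for which the flux $|u_0\cdot n|\,b^{-5/2}\dd y_0\dd u_0\dd\sigma\dd\theta$ is subinvariant. This measure is finite, hence invariant, and by Poincar\'e recurrence the flight times have infinite sum.

Let body $3$ perform an independent stationary billiard. At a given time it is within distance $\delta$ of $q_0$ with probability $\cO(\delta^3)$. Both paths are locally Lipschitz, so they almost surely never meet.

\emph{Convergence.} Generate the directions of body $3$ from a fixed independent sequence of random variables. Condition on this sequence and on the initial state of body $3$. As long as the binary keeps away from it, its path converges to the billiard path. We show by induction that the successive entrance times and states of the binary converge jointly in law.

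An encounter with finitely many regular impacts depends continuously on its entrance state, on the directions drawn and on $\varepsilon\ge0$. By Lemma~\ref{lem:point}, all variables except $\theta$ then converge at the next entrance. It remains to prove that this phase becomes uniform and independent of the past and of the other variables.

Condition on the state just before an impact of the binary. By Skorokhod's theorem we may assume that it converges. Consider those directions $\omega$ for which this impact is the last one of the limit encounter. From the exact state after the impact, compute $b$ and the time $t_{\rm fl}$ of straight flight to the next entrance, and put $\Theta_\varepsilon(\omega):=\varpi(b)\,t_{\rm fl}$. By Lemma~\ref{lem:point}, $q_0$ deviates from the straight line by $\varepsilon$ times the twice integrated limit of $m_3\ba(q_3-q_0)$, up to $o(\varepsilon)$, while $b$ changes by $\cO(\varepsilon^2)$. Hence the next entrance phase is
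\[
\varepsilon^{-1}\Theta_\varepsilon(\omega)+R(\omega)+o(1)
\]
for almost every such $\omega$, with a measurable function $R$ independent of $\varepsilon$. Locally in $C^2$, $\Theta_\varepsilon$ converges to
\[
\Theta=\Const\,\big(K_3+\tfrac12m_0|u_0|^2\big)^{3/2}\;\frac{l(u_0/|u_0|)}{|u_0|},
\]
where $l$ is the length of the chord from the point of impact in the given direction.

As a function of $u_0$, $\Theta$ has nonzero radial derivative except at one value of $|u_0|$. As $\omega$ varies, $u_0$ moves on a sphere with normal $\omega$. So $\mathrm d_\omega\Theta=0$ requires $\nabla\Theta(u_0)$ to be parallel to the velocity of the reflected body. This is a null set of velocities $(u_1,u_2)$, hence a null set for the flux. For almost every state before the impact we therefore have $\mathrm d_\omega\Theta\ne0$ almost everywhere. Integration by parts and approximation in $L^1$ give
\[
\int\exp(2\pi\mathrm ik\,\Theta_\varepsilon/\varepsilon)\,\psi(\omega)\dd\omega\longrightarrow0\qquad(k\in\mathbb Z\setminus\{0\})
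\]
for every integrable $\psi$ on the set of directions considered. This is the required equidistribution. For the first entrance it follows directly from the uniform initial phase.
\end{proof}

\subsection{The Flux towards High Energies}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $A\subset\Gamma^+$ be relatively compact, and let $f$ be the probability of visiting $A$ at some step $k\ge0$. Then $e_A:=f-Pf$ vanishes off $A$, and on $A$ it is the probability of never returning. It suffices to prove $e_A=0$. Indeed, applied to a countable base, this shows that the chain almost surely returns infinitely often to every neighbourhood of almost every starting point. Segments depend continuously on their starting point, so $t^+=\infty$ and the motion is recurrent.

For $N=2$ we have $\mu(\Gamma^+)\le\Const\int_{\partial\Omega\times\Omega}|y-q|^{-5/2}\dd y\dd q<\infty$. Invariance of $\mu$ gives $\int e_A\dd\mu=0$.

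Let $N=3$, let $d_i$ be the distance from body $i$ to its nearest neighbour, and put
\[
\Psi:=\min_i\max\{K_i,\Lambda/d_i\}.
\]
This function is locally Lipschitz and unchanged by reflections. If $\{1,2\}$ is the closest pair, then $\Psi=\max\{K_3,\Lambda/d_3\}\le\Lambda/r$. All speeds are $\cO(r^{-1/2})$, so \eqref{eq:marginal} gives
\begin{equation}\label{eq:sublevel}
\mu\{\Psi\le3v^2\}\le\Const\,v^3 .
\end{equation}

Choose a smooth $\phi:\R\to[0,1]$ with $\phi=1$ on $(-\infty,1]$ and $\phi=0$ on $[2,\infty)$, and put $\chi:=\phi(\Psi/v^2)$. Invariance of $\mu$ gives $\int(\chi\circ T)\,Pf\dd\mu=\int\chi f\dd\mu$. Extend $f$ to $M$ as a constant along segments. Then
\begin{equation}\label{eq:capacity}
\int_{\Gamma^+}e_A\,(\chi\circ T)\dd\mu=\int_{\Gamma^+}f\,(\chi\circ T-\chi)\dd\mu=\int_Mf\dot\chi\dd\lambda .
\end{equation}
The left side tends to $\int e_A\dd\mu$ as $v\to\infty$. We show that the right side tends to zero. By symmetry, it is enough to treat the region where $\{1,2\}$ is the closest pair.

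On the support of $\dot\chi$ we have $r\le\Lambda v^{-2}$, $|u_3|\le\Const\,v$ and $|\dot\Psi|\le\Const\,r^{-1/2}d_3^{-2}$. By \eqref{eq:marginal}, for fixed $\delta>0$,
\[
\int_{d_3\le3\delta}|\dot\chi|\dd\lambda\le\Const\,v^{-2}\cdot v^3\cdot\delta\int_0^{\Lambda v^{-2}}r^{-1/2}\dd r\le\Const\,\delta .
\]
Where $d_3\ge\delta/2$ and $\dot\chi\ne0$, we have $\Psi=K_3$ for large $v$. In normalized variables define the bounded continuous function
\[
Q:=\big(1-\phi(|q_0-q_3|/\delta)\big)\,\phi'(K_3)\;m_0m_3\,u_3\cdot\ba(q_0-q_3).
\]
It is odd in $u_3$. The contribution of our region to \eqref{eq:capacity} is
\begin{equation}\label{eq:contribution}
v^{-1}\lambda(M_v)\,\Ex_v[fQ]+\cO(\delta)+o(1),
\end{equation}
where $\Ex_v$ refers to the motion of Lemma~\ref{lem:decouple}. We use this motion with $\beta=1$ whatever value of $\beta$ defines $f$. Let $f_t$ and $Q_t$ be the values at normalized time $t$, set to zero after the lifetime.

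The law at time $t$ is bounded by $\lambda/\lambda(M_v)$, and by Lemma~\ref{lem:decouple} it gives mass $1-o(1)$ to $M_v$. Hence
\[
\Ex_v[f_tQ_t]=\Ex_v[f_0Q_0]+o(1).
\]
Next, $f_t-f_0$ is the sum of the increments $f(X_{k+1})-f(X_k)$ over the impacts up to time $t$. With probability $1-o(1)$, all of these impacts satisfy $\Psi\le3v^2$. By the domination property, the Cauchy--Schwarz inequality and \eqref{eq:sublevel},
\[
\Ex_v|f_t-f_0|\le o(1)+\Const\,\frac{t}{v\,\lambda(M_v)}\,v^{3/2}\,\cE_1(f)^{1/2}=o(1).
\]
Here $\cE_1(f)<\infty$ by Lemma~\ref{lem:energy} and \eqref{eq:DE}. Averaging over $t\in[0,\tau]$, we conclude that
\[
\limsup_{v\to\infty}\big|\Ex_v[fQ]\big|^2\le\Ex\Big(\frac1\tau\int_0^\tau Q_t\dd t\Big)^2,
\]
where the right side refers to the limit process.

For the free billiard with cosine reflection, the law of position and direction converges in total variation to the uniform law, uniformly in the initial state \cite[Theorems~2.2 and~2.4]{CPSV}. Given its speed, which lies in a compact interval, body $3$ is independent of $q_0$. Since $Q$ is odd in $u_3$, it follows that $\Ex[Q_tQ_{t'}]\to0$ uniformly as $|t-t'|\to\infty$. Letting $\tau\to\infty$ gives $\Ex_v[fQ]\to0$. Finally we let $\delta\downarrow0$ in \eqref{eq:contribution} and obtain $\int e_A\dd\mu=0$.
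\end{proof}

\end{document}
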